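# An abstract characterization of AF algebras and of A𝕋 algebras of real rank zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** A separable C\*-algebra of real rank zero is an A𝕋 algebra if and only if it is nuclear, has stable rank one and unperforated ordered K-theory, and all its ideals satisfy the UCT. No simplicity, 𝒵-stability or inductive limit structure is assumed. This proves the first form of Elliott's conjecture under hypotheses that are all necessary. It also gives the abstract characterization of AF algebras asked for by Effros. Both results follow from a KK-rigidity theorem for non-simple algebras, which does not use the UCT.

## 1. Introduction

Effros [Ef] asked for an abstract characterization of AF algebras. Elliott [El2] classified the A𝕋 algebras of real rank zero, simple or not, by the scaled ordered group $K_*=K_0\oplus K_1$. Its positive cone consists of the pairs $([p],[u])$ with $u$ a unitary in $pM_n(A)p$. He suggested that his theorem might cover all separable nuclear algebras of real rank zero and stable rank one with torsion-free K-theory. This was the first form of the Elliott conjecture (see [Ro]).

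An A𝕋 algebra has two further properties. Its ideals satisfy the UCT, and $K_*$ is *unperforated*: if $nx\ge0$ for some $n\ge1$, then $x\ge0$. For real rank zero and stable rank one, this says that $K_0(A)$ is unperforated and every $K_1(A/I)$ is torsion-free. We show that nothing else is needed.

**Theorem A.** *A separable C\*-algebra $A$ of real rank zero is an A𝕋 algebra if and only if $A$ is nuclear, $A$ has stable rank one, $K_*(A)$ is unperforated, and every closed ideal of $A$ satisfies the UCT.*

**Corollary B.** *A separable C\*-algebra is AF if and only if it is nuclear, has real rank zero and stable rank one, has unperforated $K_0$ and zero $K_1$, and all its closed ideals satisfy the UCT.*

Let $\mathcal R$ be the class of unital separable nuclear C\*-algebras $A$ of real rank zero and stable rank one whose Murray–von Neumann semigroup $V(A)$ is almost unperforated. This means that $(k+1)x\le ky$ implies $x\le y$. Torsion in K-theory is allowed.

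**Theorem C.** *Let $A,B\in\mathcal R$ and let $\varphi:B\to A$ be a unital homomorphism. Suppose that $V(\varphi)$ is an isomorphism and that $\varphi^{-1}(I)\to I$ is a KK-equivalence for every ideal $I$ of $A$. Then $\varphi$ is approximately unitarily equivalent to an isomorphism.*

**Corollary D.**

1. *Homotopy equivalent algebras in $\mathcal R$ are isomorphic.*
2. *Let $A$ be separable and nuclear, of real rank zero and stable rank one, with all ideals satisfying the UCT. Then $A\otimes\mathcal Q$ is A𝕋, where $\mathcal Q$ is the universal UHF algebra. In particular, $A$ embeds in an AF algebra.*

### Previous results

- For AH algebras with bounded dimension, Theorem A follows from the reduction theorems of Dadarlat and Gong (see [DG]). Gong, Jiang, Li and Pasnicu extended these to the ideal property [GJLP1, GJLP2].
- For simple 𝒵-stable algebras it follows from classification [Li2, TWW, CETWW, CGSTW]. The 2026 preprint [O1] derives 𝒵-stability from strict comparison for simple non-elementary nuclear algebras. The extension theorems of Brown [Br1] and Lin–Rørdam [LR] then cover finite ideal lattices.
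- Schafhauser [Sc2] proved KK-rigidity and homotopy rigidity for simple 𝒵-stable algebras.
- The general AF embedding theorems concern algebras with a faithful trace or with no traces; see the survey [Sc3].

To my knowledge, the statements above are new for arbitrary ideal lattices, even for 𝒵-stable algebras. I do not show that the UCT or almost unperforation is automatic.

### Method

The starting point is the key idea of [GJLP2]: when ideals are generated by projections, simplicity can be replaced by estimates made at each projection separately. In that paper a connecting map splits into a low-dimensional part and a remainder. Block by block, the remainder is dominated by point evaluations, and it is then handled by stable uniqueness.

We carry this out with no connecting maps available. Section 3 gives finite-dimensional approximations whose remainder is small at every projection. Section 4 finds the point evaluations inside the algebra. They produce copies of $\mathcal O_\infty$ acting on the remainder, which can then be removed using Kirchberg's classification of non-simple $\mathcal O_\infty$-stable algebras.

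The lifting scheme follows Schafhauser [Sc1, Sc2]. The tiling in Section 3 adapts ideas of Ornstein–Weiss [OW] and Popa [Po]; a related tracial result for simple algebras is in [O2]. Section 4 is modelled on Voiculescu's theorem and on Matui–Sato [MS].

## 2. Conventions and standard facts

Ideals are closed and two-sided. We write $I_p$ for the ideal generated by $p$, $T(A)$ for the tracial states, and $\|x\|_\tau=\tau(x^*x)^{1/2}$.

We write $A_\omega$ for the norm ultrapower. *Reindexing* means Kirchberg's ε-test [Ki, Lemma A.1]: countably many conditions $\lim_\omega h_n^{(k)}(x_n)=0$ can be satisfied simultaneously if every finite set of them can be satisfied to arbitrary accuracy.

Let $A$ have real rank zero and stable rank one. Both properties pass to corners, matrix algebras, products and ultrapowers.

**(F1) Cuts** [Br2]. For $a\ge0$ and $0<s<t$ there is a projection $c\in A$ with $\chi_{[t,\infty)}(a)\le c\le\chi_{(s,\infty)}(a)$. We call $c$ a *cut* of $a$ between $s$ and $t$. It satisfies $c\le a/s$, $cac\ge sc$ and $\|(1-c)a(1-c)\|\le t$.

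**(F2) Pinching.** Given a finite set $G\subset A$ and $\eta>0$, every projection is a finite sum of projections $f$ with $\operatorname{dist}(fxf,\mathbb Cf)<\eta$ for $x\in G$. To see this, approximate the compressions of the real and imaginary parts by elements of finite spectrum, one at a time.

**(F3) K-theory.** The semigroup $V(A)$ has cancellation and Riesz refinement, and its order ideals correspond to the ideals of $A$. The maps $K_*(I)\to K_*(A)$ are injective. For unital $A$ we have $K_1(A)=U(A)/U_0(A)$, and unitaries of finite spectrum are dense in $U_0(A)$ [Li1]. If $p\sim q$, every $x\in qAp$ is a norm limit of elements $v|x|$ with $v^*v=p$ and $vv^*=q$.

**(F4) Matrix units lift.** A homomorphism from a finite-dimensional algebra to a quotient of $A$ lifts, possibly non-unitally. Indeed, take an order zero lift $\psi$ with supporting homomorphism $\rho$. In each summand use $\rho(e_{l1})c\rho(e_{1m})$, where $c$ is a cut of $\psi(e_{11})$ between $1/3$ and $2/3$.

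**(F5) Comparison** [BR, Ha]. Let $A\in\mathcal R$ and let $p\ne0$ be a projection. Then $T(pAp)\neq\emptyset$. If $g,h$ are projections over $pAp$ with $\tau(g)<\tau(h)$ for all $\tau\in T(pAp)$, then $[g]\le[h]$.

For a projection $p$ define
$$\|x\|_{(p)}=\sup_{\tau\in T(pAp)}\tau(px^*xp)^{1/2},\qquad \|x\|_{(0)}=0 .$$
Traces on $pAp$ extend to the algebraic ideal generated by $p$. Hence, if $e$ is a projection with $[e]\le n[p]$, then
$$\|xea\|_{(p)}\le\sqrt n\,\|a\|\,\|x\|_{(e)}.\tag{1}$$
Let $p_i$ be the diagonal matrix units of a unital finite-dimensional subalgebra containing $p$. Then $p_ip\ne0$ implies $p_i\in I_p$. So (1) gives a constant $C$, independent of $x$, with
$$\|x\|_{(p)}\le C\sum_i\|x\|_{(p_i)}.\tag{2}$$

## 3. Finite-dimensional approximation at every projection

In this section $A\in\mathcal R$.

**Lemma 3.1.** *Let $D\subset A$ be finite-dimensional, $G\in D$ a projection, $X\in AG$ and $\eta>0$. There are a finite-dimensional $D^+\supset D$ and a partial isometry $v$ with $v^*v\in GD^+G$ and $vv^*\in\overline{XAX^*}$ such that, for every bounded trace $\tau$,*
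$$\|G-v^*v\|_\tau\le2\mu,\qquad\|v-X\|_\tau\le16\mu+\eta\|G\|_\tau,\qquad\text{where }\mu=\|X^*X-G\|_\tau .$$

*Proof.* Let $R$ be a cut of $XX^*$ between $1/4$ and $1/2$. Then $[R]\le[G]$.

Write $G$ as a sum of diagonal matrix units of $D$. By refinement, $[R]$ is a sum of classes of subprojections of these units. In each summand of $D$, take a common refinement of the resulting decompositions of the minimal class. Realize it by a partition of one minimal projection, and transport this partition by the matrix units. This gives a finite-dimensional $D^+\supset D$ containing a projection $Q\le G$ with $Q\sim R$.

The spectral projection of $X^*X$ for $[0,1/2)$, taken under $G$, has trace at most $4\mu^2$. Therefore
$$\|G-Q\|_\tau\le2\mu,\qquad\|(1-R)X\|_\tau\le\sqrt2\,\mu .$$
Also $\||X|-G\|_\tau\le\mu$, so $\|X(G-Q)\|_\tau\le3\mu$. Thus $Y=RXQ$ satisfies $\|Y-X\|_\tau\le5\mu$.

The Araki–Yamagami inequality $\||Y|-|X|\|_\tau\le\sqrt2\|Y-X\|_\tau$ now gives $\||Y|-Q\|_\tau\le11\mu$. By (F3), choose $v$ from $Q$ to $R$ with $\|Y-v|Y|\|\le\eta$. ∎

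**Proposition 3.2.** *Let $F\subset A$ be a finite set of self-adjoint contractions and let $\varepsilon>0$. There are a finite-dimensional $D\subset A$ and self-adjoint contractions $d_a\in D$ with $\|a-d_a\|_{(1)}<\varepsilon$ for $a\in F$.*

*Proof.* Fix $0<\delta<1/32$. Let $T\subset A$ be a full matrix algebra with unit $e$. Averaging over $U(T)$ gives an expectation $E_T:eAe\to eAe\cap T'$ that preserves all traces. Its range is isomorphic to a corner of $A$.

Call $T$, together with self-adjoint contractions $t_a\in T$, a *tile* if
$$\Big\|E_T\Big(\sum_{a\in F}e(a-t_a)^2e\Big)\Big\|\le\delta .$$
For a tile, every projection $g\in eAe\cap T'$ and every trace $\tau$ satisfy
$$\|(a-t_a)g\|_\tau^2\le\delta\tau(g).\tag{3}$$

*Step 1: a fractional cover by tiles.* Fix $\tau\in T(A)$. The von Neumann algebra of its GNS representation is hyperfinite [Co]. By Kaplansky's theorem it embeds in the quotient of $\ell^\infty(A)$ by the $\|\cdot\|_\tau$-null sequences. So (F4) gives a finite-dimensional algebra $\bigoplus_jT_j\subset A$, whose unit has trace greater than $3/4$, containing self-adjoint contractions $t_a$ with $\sum_a\|a-t_a\|_\tau^2<\delta/8$.

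Let $e_j$ be the unit of $T_j$. Let $c_j\in e_jAe_j\cap T_j'$ be a cut of $E_{T_j}(\sum_ae_j(a-t_a)^2e_j)$ between $\delta/2$ and $\delta$. Then $\sum_j\tau(c_j)\le1/4$. The nonzero algebras $T_j(e_j-c_j)$ are therefore orthogonal tiles of total trace greater than $1/2$.

By compactness of $T(A)$ and the minimax theorem, a convex combination of such families works for all traces. That is, there are tiles $(T_i,t_{a,i})$, $1\le i\le n$, with units $e_i$, and weights $\lambda_i\ge0$, such that
$$s=\sum_i\lambda_ie_i\le1,\qquad\tau(s)\ge1/2\quad(\tau\in T(A)).$$

*Step 2: greedy selection.* Put $S_0=0$. Given $S_{i-1}$, let $e_i-g_i\in e_iAe_i\cap T_i'$ be a cut of $E_{T_i}(e_iS_{i-1}e_i)$ between $\delta$ and $2\delta$. Put $S_i=S_{i-1}+g_i$. For every $\tau\in T(A)$,
$$\tau(g_iS_{i-1})\le2\delta\tau(g_i),\qquad\tau(S_ne_i)\ge\tau(g_i)+\tau(S_{i-1}(e_i-g_i))\ge\delta\tau(e_i).$$
Hence $\tau(S_n)\ge\tau(S_ns)\ge\delta/2$.

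Work in $M_n(A)$ with the unnormalized trace. Let $G=\operatorname{diag}(g_i)$, and let $X$ have first row $(g_1,\dots,g_n)$ and all other rows zero. Then
$$\tau(G)\ge\delta/2,\qquad\|X^*X-G\|_\tau^2=2\sum_i\tau(g_iS_{i-1})\le4\delta\tau(G).$$
Apply Lemma 3.1 to $\bigoplus_iT_ig_i$ with $\eta=\sqrt\delta$. We obtain $v$ with $R=vv^*\in A$ and
$$\tau(R)\ge\tau(G)/2,\qquad\|v-X\|_\tau\le33(\delta\tau(G))^{1/2}.$$

Put $t_a=\operatorname{diag}(t_{a,i}g_i)$. By (3), $\|aX-Xt_a\|_\tau^2\le\delta\tau(G)$. Hence $\|av-vt_a\|_\tau\le67(\delta\tau(G))^{1/2}$. The contractions $vt_av^*$ lie in a finite-dimensional algebra with unit $R$, and for all $\tau\in T(A)$,
$$\tau(R)\ge\delta/4,\qquad\|aR-vt_av^*\|_\tau^2\le10^4\delta\,\tau(R).\tag{4}$$

*Step 3: iteration.* Put $q_0=1$. Apply (4) in $q_{k-1}Aq_{k-1}$ to the compressions of $F$. This gives a projection $R_k$ and approximants $d_{a,k}$. Put $q_k=q_{k-1}-R_k$, and stop if $q_k=0$. The terms on the right of
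$$a-\sum_{k\le m}d_{a,k}=\sum_{k\le m}(q_{k-1}aR_k-d_{a,k})+\sum_{k\le m}R_kaq_k+q_maq_m$$
are orthogonal in $L^2(\tau)$. So the squared norm of the left side is at most $2\cdot10^4\delta+(1-\delta/4)^m$. Choose $\delta$ small and then $m$ large. ∎

**Lemma 3.3.** *Let $D\subset A$ be a unital finite-dimensional subalgebra, $a\in A$ and $\varepsilon>0$. There are a finite-dimensional $D^+\supset D$ and $d\in D^+$ with $\|a-d\|_{(1)}<\varepsilon$.*

*Proof.* By Proposition 3.2 there are finite-dimensional $C_n\subset A$ such that every element of $A$ is a $\|\cdot\|_{(1)}$-limit of a bounded sequence from the $C_n$. Apply (F4) to $\prod C_n$. It gives homomorphisms $\theta_n:D\to C_n$ with $\|\theta_n(x)-x\|_{(1)}\to0$ for $x\in D$.

Let $e^j_{lm}$ be matrix units of $D$. For each $j$, apply Lemma 3.1 to $G=\theta_n(e^j_{11})$ and $X=e^j_{11}G$ with $\eta=1/n$, enlarging $C_n$ each time. Call the resulting partial isometry $v_{n,j}$, and put
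$$v_n=\sum_{j,l}e^j_{l1}v_{n,j}\theta_n(e^j_{1l}).$$
Then $v_n$ is a partial isometry with $v_n^*v_n\in C_n$ and $\|v_n-1\|_{(1)}\to0$. It satisfies $xv_n=v_n\theta_n(x)$ for $x\in D$. For large $n$, take $D^+=v_nC_nv_n^*\oplus D(1-v_nv_n^*)$. ∎

**Proposition 3.4.** *Let $D\subset A$ be a unital finite-dimensional subalgebra, $P\subset D$ a finite set of projections, $F\subset A$ a finite set of self-adjoint contractions, $x\in A$ a projection and $\varepsilon>0$. There is a finite-dimensional $D^+\supset D$ containing*

- *a projection $e\in I_x$ with $\|(1-e)x\|<\varepsilon$, and*
- *self-adjoint elements $d_a$ with $\|d_a\|\le2$ and $\|a-d_a\|_{(p)}<\varepsilon$ for all $a\in F$ and $p\in P$.*

*Proof.* Every ideal $I$ has an approximate unit of projections commuting with $D$. These are the projections $\sum_{j,l}e^j_{l1}g_je^j_{1l}$, where $g_j$ runs through an approximate unit of projections of $e^j_{11}Ie^j_{11}$. Adjoining one of them for $I=I_x$ gives the first assertion.

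Fix $a\in F$, $p\in P$ and $\eta>0$. Choose such a projection $e\in I_p$ with $e\ge p$ and $\|(1-e)ap\|<\eta$. Apply Lemma 3.3 to $De\subset eAe$ and $eae$, and add the summand $D(1-e)$. By (1), this gives an enlargement of $D$ containing an element $d_{a,p}$ with $\|a-d_{a,p}\|_{(p)}<2\eta$. Do this successively for all pairs $(a,p)$, and call the result $D_1$.

It remains to remove the dependence on $p$. Apply (F2) to a minimal projection in each summand of $D_1$ and to the corresponding matrix entries of $F$. We get a partition of unity $(z_i)$ in $A\cap D_1'$ such that, for $a\in F$, the element $E(a)=\sum_iz_iaz_i$ is within $\eta$ of a self-adjoint $d_a\in D^+=\bigoplus_iD_1z_i$.

The map $E$ fixes $D_1$. It is contractive for $\|\cdot\|_{(p)}$ because each $z_i$ commutes with $p$. Hence
$$\|a-d_a\|_{(p)}\le\eta+2\|a-d_{a,p}\|_{(p)}<5\eta .\qquad∎$$

## 4. Point evaluations and commuting isometries

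We use the following theorem of Kirchberg and Rørdam ([KR, Proposition 4.2]; see [Ga1, Theorem 2.5]). Let $A$ be separable and nuclear. Let $\mathcal C$ be a point-norm closed convex cone of completely positive maps $A\to A$ that is closed under
$$\psi\mapsto\sum_{l,m}c_l^*\psi(r_l^*\,\cdot\,r_m)c_m\qquad(r_l,c_l\in A).$$
Then $\mathrm{id}_A\in\mathcal C$ provided each $a\ge0$ lies in the ideal generated by $\{\psi(a):\psi\in\mathcal C\}$.

**Lemma 4.1.** *Let $A\in\mathcal R$, let $F\subset A$ be finite and let $\varepsilon>0$. There are finitely many projections $f_i\in A$ and elements $r_{il},c_{il}\in A$ with the following property. Let $\rho:A\to C$ be a unital homomorphism, $k\in C$ a contraction, and $S_i\in\rho(f_i)C\rho(f_i)$ partial isometries with*
$$S_i^*\rho(A)S_j=0\quad(i\ne j),\qquad S_i^*S_i\rho(a)k=\rho(f_ia)k\quad(a\in A).$$
*Then $t=\sum_{i,l}\rho(r_{il})S_i\rho(c_{il})k$ satisfies $\|t^*\rho(a)t-k^*\rho(a)k\|<\varepsilon$ for $a\in F$. Each $f_i$ may be replaced by an equivalent projection.*

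*Proof.* By (F2) and refinement, choose successively finer finite partitions of unity $P_n$ such that:

- $\max_{f\in P_n}\operatorname{dist}(fxf,\mathbb Cf)\to0$ for each $x\in A$;
- every projection of $A$ is equivalent to a sum of members of some $P_n$.

The maps $x\mapsto\sum_{f\in P_n}fxf$ then converge pointwise in norm. The limit $E$ is unital and completely positive, and it fixes every member of every $P_n$.

Let $a\ge0$. Each projection in $\overline{aAa}$ is equivalent to a projection $p$ fixed by $E$. We can write $p=r^*ar$ for some $r$, so $p=E(r^*ar)$. The quoted theorem therefore applies to the cone generated by $E$. It gives a finite sum with
$$\Big\|a-\sum_{\alpha,l,m}c_{\alpha l}^*E(r_{\alpha l}^*ar_{\alpha m})c_{\alpha m}\Big\|<\varepsilon/2\qquad(a\in F).$$

Given $\eta>0$, choose $n$ and scalars $\lambda_f(x)$ with $\|fxf-\lambda_f(x)f\|<\eta$ for all $f\in P_n$ and all $x=r_{\alpha l}^*ar_{\alpha m}$, $a\in F$. Then $\|E(x)-\sum_f\lambda_f(x)f\|\le\eta$.

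Use the indices $i=(\alpha,f)$, with $f_i=f$, $r_{il}=r_{\alpha l}$ and $c_{il}=c_{\alpha l}$. For fixed $\alpha$, the corners $\rho(f)C\rho(f)$ are orthogonal. So $\sum_fS_{\alpha,f}^*\rho(x)S_{\alpha,f}$ is within $\eta$ of $\sum_f\lambda_f(x)S_{\alpha,f}^*S_{\alpha,f}$. The latter acts on $\rho(A)k$ as $\rho(\sum_f\lambda_f(x)f)$.

The cross terms $i\ne j$ in $t^*\rho(a)t$ vanish. The total error is thus at most
$$\varepsilon/2+2\eta\sum_{\alpha,l,m}\|c_{\alpha l}\|\|c_{\alpha m}\|,$$
which is less than $\varepsilon$ for small $\eta$. To replace $f_i=w^*w$ by $ww^*$, use $r_{il}w^*$ and $wc_{il}$. ∎

Let $K$ be a separable C\*-algebra, with corona map $q:M(K)\to Q(K)$. Call a unital homomorphism $\beta:B\to M(K)$ *ample* if $\beta(f)K\beta(f)$ is stable for every projection $f\in B$. For a homomorphism $t$ defined on $\mathcal O_\infty$, let $t_1,t_2,\dots$ denote the images of the generating isometries.

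**Lemma 4.2.** *Let $B\subset A$ be a unital inclusion in $\mathcal R$ with $V(B)=V(A)$, and let $\beta:B\to M(K)$ be ample.*

*(a) Suppose that homomorphisms $\rho,\rho':A\to M(K)$ extend $\beta$ and agree modulo $K$. Then there are unital homomorphisms $t,t':\mathcal O_\infty\to M(K)_\omega$, commuting with $\rho(A)$ and $\rho'(A)$ respectively, which agree modulo $K_\omega$ and satisfy $Kt_k=0$ for all $k$.*

*(b) If a homomorphism $\bar\rho:A\to Q(K)$ extends $q\beta$, then $Q(K)_\omega\cap\bar\rho(A)'$ contains a unital copy of $\mathcal O_\infty$.*

*Proof.* Let $f_1,\dots,f_m$ be images under $\beta$ of projections, with repetitions allowed. Let $\mathcal S\subset M(K)$ be separable. We claim that there are $S_i\in f_iM(K)_\omega f_i$ with
$$S_i^*S_i=f_i,\qquad KS_i=0,\qquad S_i^*\mathcal SS_j=0\quad(i\ne j).\tag{5}$$

By stability, the corner $f_iM(K)f_i$ contains isometries $w_{i,n}$ whose ranges are orthogonal and sum strictly to $f_i$. Thus $w_{i,n}^*y\to0$ for each $y\in K$. Write $f_i=\sum_ld_{i,l}^2$ strictly, with $d_{i,l}\in(f_iKf_i)_+$. For distinct indices $n(i,l)$, the series
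$$S_i=\sum_lw_{i,n(i,l)}d_{i,l}$$
converges strictly, and $S_i^*S_i=f_i$.

Fix finite self-adjoint sets $Y\subset K$ and $G\subset M(K)$, and $\eta>0$. Enumerate the pairs $(i,l)$. At the $r$-th pair choose $n(i,l)$ so large that $\|w_{i,n(i,l)}^*y\|<\eta4^{-r}$ for every $y\in Y$, and for every $y$ that is an element of $G$ times a previously chosen term. Summing these estimates gives $\|yS_i\|\le\eta$ and $\|S_i^*xS_j\|\le\eta$ for $y\in Y$, $x\in G$ and $i\ne j$. This proves (5).

Now take the data of Lemma 4.1 with all $f_i$ in $B$. Apply (5) to $n$ copies of the list $(\beta(f_i))$, with $\mathcal S$ containing $\rho(A)$ and $\rho'(A)$. Lemma 4.1, with the contraction equal to $1$, gives elements $t_1,\dots,t_n$ for $\rho$ and $t_1',\dots,t_n'$ for $\rho'$. They satisfy
$$t_j^*\rho(a)t_k\approx\delta_{jk}\rho(a),\qquad t_j'^*\rho'(a)t'_k\approx\delta_{jk}\rho'(a),\qquad t_k-t_k'\in K_\omega,\qquad Kt_k=0 .$$
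Reindexing makes these relations exact for all $a,j,k$. An element $t$ with $t^*\rho(a)t=\rho(a)$ for all $a$ is an isometry commuting with $\rho(A)$. This proves (a).

For (b), take $\mathcal S$ with $q(\mathcal S)=\bar\rho(A)$ and use the images of the $S_i$ in $Q(K)_\omega$. ∎

## 5. Existence and uniqueness of lifts

A map as in Theorem C is injective, since every nonzero ideal contains a nonzero projection. In Sections 5–7 we regard it as an inclusion $B\subset A$. Then $I\mapsto I\cap B$ is an isomorphism of ideal lattices. We identify $a$ with $a\otimes1\in A\otimes\mathcal O_\infty$.

**Lemma 5.1.** *Let $F\subset A$ be finite and let $\varepsilon>0$. There are a unital homomorphism $\kappa:A\to B\otimes\mathcal O_\infty$ and a path of unitaries $(w_s)_{s\in[0,1]}$ in $A\otimes\mathcal O_\infty$, with $w_0=1$, such that*
$$\|w_1aw_1^*-\kappa(a)\|<\varepsilon\quad(a\in F),\qquad\|[w_s,b]\|<\varepsilon\quad(b\in F\cap B).$$

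*Proof.* Both algebras are tight over $X=\operatorname{Prim}A$. We use three known results about separable nuclear tight $X$-algebras.

1. An equivariant homomorphism that is a KK-equivalence on every ideal is invertible in $E(X)$ [DM, Theorem 3.10], and hence in $KK(X)$ [Ga1].
2. For unital $\mathcal O_\infty$-stable algebras, an invertible $KK(X)$-class preserving the class of the unit is induced by an equivariant isomorphism (Kirchberg; see [Ga2, Theorem G]).
3. Two unital homomorphisms between such algebras are asymptotically unitarily equivalent if they induce the given identification of ideal lattices and have the same $KK(X)$-class [Ga2, Theorem F].

These give an isomorphism $\Theta:B\otimes\mathcal O_\infty\to A\otimes\mathcal O_\infty$ and a unitary path $(z_s)_{s\ge0}$ with $z_s\Theta(x)z_s^*\to x$ for all $x\in B\otimes\mathcal O_\infty$.

Choose $s_0$ such that $\|z_s\Theta(b)z_s^*-b\|<\varepsilon/2$ for $s\ge s_0$ and $b\in F\cap B$. Put $\kappa(a)=\Theta^{-1}(z_{s_0}^*az_{s_0})$. Take the path $z_sz_{s_0}^*$ for $s_0\le s\le s_1$, with $s_1$ large. ∎

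**Proposition 5.2 (existence).** *Let $\beta:B\to M(K)$ be ample, and let $\bar\rho:A\to Q(K)$ be a homomorphism extending $q\beta$. There is a homomorphism $\sigma:A\to M(K)_\omega$ with $q\sigma=\bar\rho$ and $\sigma|_B=\beta$.*

*Proof.* We first find a unital homomorphism $t:\mathcal O_\infty\to M(K)_\omega\cap\beta(B)'$ such that $qt$ commutes with $\bar\rho(A)$.

Fix $n$, a finite set $F\subset A$ and $\varepsilon>0$. Lemma 4.2(b) gives contractions $x_0,\dots,x_n\in M(K)$ with
$$\|q(x_j^*x_k)-\delta_{jk}\|<\varepsilon,\qquad\|[q(x_k),\bar\rho(a)]\|<\varepsilon\quad(a\in F).$$
Lemma 4.2(a), applied to $B\subset B$, gives isometries $s_k\in M(K)_\omega\cap\beta(B)'$ with orthogonal ranges and $Ks_k=0$. A quasicentral approximate unit gives a positive contraction $e\in K_\omega\cap\beta(B)'$ acting as a unit on $K$. Put
$$t_k=x_0s_ke^{1/2}+x_k(1-e)^{1/2}\qquad(1\le k\le n).$$
For $y\in M(K)$, both $\|ys_k\|$ and $\|y(1-e)^{1/2}\|$ are at most $\|q(y)\|$. Hence
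$$\|t_j^*t_k-\delta_{jk}\|\le4\varepsilon,\qquad\|[t_k,\beta(b)]\|\le2\varepsilon\quad(b\in F\cap B),\qquad q(t_k)=q(x_k).$$
Reindexing gives $t$. We obtain homomorphisms
$$\Phi=\beta\times t:B\otimes\mathcal O_\infty\to M(K)_\omega,\qquad\Psi=\bar\rho\times qt:A\otimes\mathcal O_\infty\to Q(K)_\omega,$$
and $\Psi$ extends $q\Phi$.

Take $\kappa$ and $(w_s)$ from Lemma 5.1. We claim that there is a unitary $W\in M(K)_\omega$ with
$$\|q(W)-\Psi(w_1)\|<\varepsilon,\qquad\|[W,\beta(b)]\|<\varepsilon\quad(b\in F\cap B).$$
Let $R\subset M(K)_\omega$ be a separable subalgebra containing $\beta(B)$ whose image contains the path $\Psi(w_s)$. A quasicentral approximate unit of $\ker q|_R$ defines an element $e'\in R_\omega\cap R'$. The formula $h\otimes q(x)\mapsto h(1-e')x$ defines a homomorphism $C_0((0,1],q(R))\to R_\omega$. It is an $R$-bimodule map, and it lifts evaluation at $1$. Apply it to $s\mapsto\Psi(w_s)-1$ and add $1$. A suitable coordinate of the resulting unitary is the required $W$.

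The homomorphism $\sigma_0=W^*\Phi(\kappa(\cdot))W$ satisfies
$$\|q\sigma_0(a)-\bar\rho(a)\|\le\varepsilon(1+2\|a\|)\quad(a\in F),\qquad\|\sigma_0(b)-\beta(b)\|\le3\varepsilon\quad(b\in F\cap B).$$
Reindexing finishes the proof. ∎

The next proof uses the Dadarlat–Eilers stable uniqueness theorem [DE] in the following form. Let $(\psi,\psi')$ be a Cuntz pair of unital representations of a separable unital nuclear algebra $C$, with class zero in $KK(C,K)$. Let $\theta$ be a faithful unital scalar representation of $C$ of infinite multiplicity. Then $\psi\oplus\theta$ and $\psi'\oplus\theta$ are approximately unitarily equivalent by unitaries in $1+K\otimes\mathbb K$. Szabó [Sz] removes $\theta$ for absorbing pairs. Our representations of $A$ need not be absorbing, so we remove it directly.

**Proposition 5.3 (uniqueness).** *Suppose that homomorphisms $\rho,\rho':A\to M(K)$ agree modulo $K$ and restrict to the same ample $\beta$ on $B$. Then they are approximately unitarily equivalent by unitaries in $1+K$.*

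*Proof.* Fix a finite set $F\subset A$ and $\varepsilon>0$. Take $\kappa$ and $w=w_1$ from Lemma 5.1, and $t,t'$ from Lemma 4.2(a). Let $\theta$ be a unital representation of $\mathcal O_\infty$ on $\ell^2$ of infinite multiplicity. Define homomorphisms $A\otimes\mathcal O_\infty\to M(K)_\omega\otimes\mathcal B(\mathbb C\oplus\ell^2)$ by
$$\Gamma(a\otimes x)=\rho(a)t(x)\oplus(\rho(a)\otimes\theta(x)),$$
$$\Gamma'(a\otimes x)=\rho'(a)t'(x)\oplus(\rho(a)\otimes\theta(x)).$$
They agree modulo $K_\omega\otimes\mathbb K$.

The algebra $H=K_\omega\cap C^*(t(\mathcal O_\infty),t'(\mathcal O_\infty))$ is separable and commutes with $\beta(B)$. The pair $(t,t')$ has class zero in $KK(\mathcal O_\infty,H)$, because $t(1)=t'(1)$ and $\mathbb C\to\mathcal O_\infty$ is a KK-equivalence. So unitaries in $1+H\otimes\mathbb K$ approximately conjugate $t\oplus\theta$ to $t'\oplus\theta$.

These unitaries commute with $\beta(B)\otimes1$. They therefore approximately conjugate $\Gamma$ to $\Gamma'$ on $B\otimes\mathcal O_\infty$. Choose one, $z$, that does so within $\varepsilon$ on $\kappa(F)$. Then $\Gamma'(w)^*z\Gamma(w)$ lies in $1+K_\omega\otimes\mathbb K$, and it conjugates $\Gamma(a)$ to within $3\varepsilon$ of $\Gamma'(a)$ for $a\in F$.

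Perturb this unitary into a matrix algebra and take a coordinate. We get $n$ and a unitary $v\in1+M_{n+1}(K)$ with
$$\|v\Delta(a)-\Delta'(a)v\|<4\varepsilon\quad(a\in F),$$
where $\Delta=\rho\oplus\rho^{\oplus n}$ and $\Delta'=\rho'\oplus\rho^{\oplus n}$.

Let $X$ be the row $(1,t_1,\dots,t_n)$. Since $Kt_k=0$, we have $y(X^*X-1)y'=0$ for $y,y'\in M_{n+1}(K)$. Thus $\Lambda(y)=XyX^*$ defines a homomorphism $M_{n+1}(K)\to K_\omega$.

Moreover $\rho(a)X=X\Delta(a)$. Since $(\rho'(a)-\rho(a))t_k=0$, also $\rho'(a)X=X\Delta'(a)$. Finally $\Lambda(\Delta(a)-\Delta'(a))=\rho(a)-\rho'(a)$. So the unitary $u=1+\Lambda(v-1)$ satisfies
$$u\rho(a)-\rho'(a)u=\Lambda\big(v\Delta(a)-\Delta'(a)v\big).$$
For $a\in F$ this has norm less than $4\varepsilon$. Take a suitable coordinate of $u$. ∎

## 6. Remainders that are small at every projection

For $x=(x_n)\in A_\omega$ put $\|x\|_{(p)}=\lim_\omega\|x_n\|_{(p)}$, computed with the traces of $pAp$. Define
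$$J=\{x\in A_\omega:\|x\|_{(p)}=\|x^*\|_{(p)}=0\text{ for all projections }p\in B\},$$
$$N=\{c\in A_\omega:cJ+Jc\subset J\}.$$
Then $J$ is a hereditary subalgebra of $A_\omega$ and an ideal of $N$.

Apply Proposition 3.4 repeatedly to $B$. Starting from any unital finite-dimensional $D_1\subset B$, we get finite-dimensional algebras $D_1\subset D_2\subset\cdots\subset B$ with two properties.

- **(E1)** For each projection $p\in B$ and each $\varepsilon>0$, some projection $e\in I_p\cap\bigcup D_n$ satisfies $\|(1-e)p\|<\varepsilon$.
- **(E2)** For each $b\in B$ there is a bounded sequence $b_n\in D_n$ with $b-(b_n)\in J$.

To obtain (E2), note that traces on $pAp$ restrict to $pBp$. Note also that, by (E1), (1) and (2), membership in $J$ can be tested on a chosen set of diagonal matrix units for each $D_n$. These are countably many conditions, so membership in $J$ can be kept when reindexing.

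We record three consequences.

**(J1)** *The algebra $N$ contains $B$ and $A_\omega\cap(\bigcup D_n)'$. It contains $A$ if the inclusion is nondegenerate*, meaning that $I\cap B$ contains an approximate unit for $I$ for every ideal $I$ of $A$.

Indeed, if $c$ commutes with $p$, then (1) gives $\|xc\|_{(p)}\le\|c\|\|x\|_{(p)}$. If $c\in B$, or if $c\in A$ in the nondegenerate case, then $cp$ is approximated by elements $ecp$ with $e\in I_p\cap B$ a projection, and (1) applies again.

**(J2)** *For separable sets $S\subset N$ and $Y\subset J$, there is a positive contraction $k\in J$ that commutes with $S$ and acts as a unit on $Y$.*

This follows by reindexing a quasicentral approximate unit.

**(J3)** *For an ideal $I$ of $A$, the set*
$$L_I=\{x\in J\cap I_\omega:x(I\cap B)=(I\cap B)x=0\}$$
*is a hereditary subalgebra, invariant under multiplication by $B$ and by $A_\omega\cap B'$.* For $S$ contained in the algebra these generate, (J2) holds with $L_I$ in place of $J$, by the same proof.

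**Lemma 6.1.** *Let $C$ be $A$ or $B$, let $f\in B$ be a projection, and let $y\in f(J\cap C_\omega)f$ be positive.*

*(a) There is a partial isometry $v\in f(J\cap C_\omega)f$ with $v^*vy=y$ and $yv=0$.*

*(b) If $C=A$ and $y\in L_I$, we can also arrange that $v\in L_I$, that $Iv=0$, and that $ev=v$ for some projection $e\in(I\cap B)_\omega$.*

*Proof.* Assume $\|y\|\le1$, and choose $(D_n)$ with $f\in D_1$. Fix $n$ and $\delta>0$. Write $f=p_1+\dots+p_m$ as a sum of minimal projections of $D_n$.

Let $g_i\in p_iC_\omega p_i$ be a cut of $p_iyp_i$ between $\delta/2$ and $\delta$. Then $g_i\in J$. With $g=\sum g_i$,
$$(f-g)y(f-g)\le m\sum_i(p_i-g_i)y(p_i-g_i)\le m\delta .$$

(a) By (F5) and $V(B)=V(A)$, we have $2[g_i]\le[p_i]$ in $V(C_\omega)$. Choose $v_i\in p_iC_\omega p_i$ with $v_i^*v_i=g_i$ and $g_iv_i=0$, and put $v=\sum v_i$.

Then $\|v^*vy-y\|$ and $\|yv\|$ are at most $\sqrt{m\delta}$. Also $\|v\|_{(p_i)}=\|v^*\|_{(p_i)}=0$ for each $i$. By (2), the same holds at every projection of $D_n$. Since $n$ and then $\delta$ were arbitrary, reindexing proves (a).

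(b) Now $g_i\in L_I$, and we choose the ranges of the $v_i$ more carefully. Given a finite set $Y\subset I$, choose projections $h_i\in p_iIp_i$ with $\|x(p_i-h_i)\|<\delta$ for $x\in Y$. Choose projections $d_i\in p_i(I\cap B)p_i$ with $d_i\sim h_i$.

Then $g_i\le p_i-d_i$, and $g_i\in J$. So (F5) gives $2[g_i]\le[p_i-d_i]$, that is, $2[g_i]+[h_i]\le[p_i]$. Working in each coordinate, choose a projection $e_i\in(p_i(I\cap B)p_i)_\omega$ of class $2[g_i]+[h_i]$.

For projections $e$ and $h$, a cut $c$ of $ehe$ between $\eta/2$ and $\eta$ satisfies $[c]\le[h]$ and $\|(e-c)h\|\le\sqrt\eta$. Apply this twice in each coordinate, with $\eta\to0$. We get a subprojection $e_i'\le e_i$ orthogonal to both $h_i$ and $g_i$. By cancellation, $[g_i]\le[e_i']$.

Choose $v_i$ with range under $e_i'$. Then $v\in I_\omega$, $v(I\cap B)=0$, $(\sum e_i)v=v$, and $\|xv\|\le m\delta$ for $x\in Y$. Reindex as before. ∎

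**Corollary 6.2.** *Let $C$ be $A$ or $B$, and let $S\subset N\cap C_\omega$ be a separable C\*-algebra containing $B$. There is a separable C\*-algebra $K$ with $S\cap J\subset K\subset J\cap C_\omega$ and $SK+KS\subset K$, such that $B\to M(K)$ is ample.*

*Proof.* By Hjelmborg–Rørdam [HR], a separable algebra is stable if a dense set of its positive elements have the form $x^*x$ with $x^2=0$. For $y$ and $v$ as in Lemma 6.1(a), the element $x=vy^{1/2}$ satisfies $x^*x=y$ and $x^2=0$.

Start with $S\cap J$. Take one projection $f$ from each of the countably many equivalence classes in $B$. For a countable dense set of positive elements in each corner by $f$, adjoin such an $x$. Pass to the $S$-invariant C\*-algebra generated. Repeat countably often, and let $K$ be the closure of the union. ∎

## 7. Proof of Theorem C

### Step 1. We may assume that the inclusion is nondegenerate.

*Claim.* Let $I$ be an ideal of $A$ and let $x\in I$. There are a self-adjoint $h\in A_\omega\cap B'$ and a projection $r\in(I\cap B)_\omega$ with $(1-r)\exp(ih)x=0$.

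Let $e\in(I\cap B)_\omega\cap B'$ be a positive contraction acting as a unit on $I\cap B$. Put $y=(1-e)x$. We first show that $yy^*\in L_I$. Only membership in $J$ needs proof.

Let $p\in B$ be a projection, and let $(e_m)$ be an increasing approximate unit of projections for $p(I\cap B)p$. Since $V(B)=V(A)$, every projection of $pIp$ is subequivalent to some $e_m$. So for $\tau\in T(pAp)$, the norm of $\tau|_{pIp}$ equals $\lim_m\tau(e_m)$. It follows that
$$\tau\big((p-e_m)xx^*(p-e_m)\big)\downarrow0 .$$
By Dini's theorem the convergence is uniform in $\tau$. Since $py=p(1-e)p\cdot(p-e_m)x$ for every $m$, we get $\|y^*\|_{(p)}=0$. Hence $yy^*\in J$.

By (J3), choose a positive contraction $k\in L_I$ that commutes with $B$ and $e$ and satisfies $ky=y$. Take data $f_i,r_{il},c_{il}\in B$ from Lemma 4.1, applied to $B$. Let $(b_n)$ be dense in the unit ball of $B$. Choose partial isometries $S_i$ successively by applying Lemma 6.1(b) to
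$$\sum_n2^{-n}f_ib_n\Big(k^2+\sum_{j<i}S_jS_j^*\Big)b_n^*f_i .$$
These $S_i$ satisfy the hypotheses of Lemma 4.1. They also satisfy $S_i^*Bk=0$ and $IS_i=0$.

The resulting element $t$ has $kt=0$ and $t^*x=0$. There is a projection $r\in(I\cap B)_\omega$ with $rt=t$ and $re=e$. After reindexing we keep these relations and have $t^*bt=k^2b$ for all $b\in B$. Consequently $t$ commutes with $B$, $t^*t=k^2$ and $t^2=0$.

Define $h$ by $ih=\frac\pi2(t-t^*)$. Since $t^*k^jx=0$ for all $j\ge0$, the exponential series gives
$$\exp(ih)x\in\cos(\pi k/2)x+tA_\omega .$$
Also $\cos(\pi k/2)y=0$, so $\cos(\pi k/2)x=e\cos(\pi k/2)x$. Thus $r\exp(ih)x=\exp(ih)x$, which proves the claim.

Now let $(x_n)$ be a dense sequence in the projections of $A$, with every term repeated infinitely often. Put $\varphi_0=\varphi$. Apply the claim to $\varphi_{n-1}$, $I_{x_n}$ and $x_n$, and take a coordinate. We obtain $\varphi_n=\operatorname{Ad}\exp(-ih_n)\circ\varphi_{n-1}$ and a projection $r_n\in I_{x_n}\cap B$ with
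$$\|(1-\varphi_n(r_n))x_n\|<2^{-n}.$$
We can require that $h_n$ commutes within $2^{-n}$ with the images under $\varphi_{n-1}$ of $b_1,\dots,b_n$ and $r_1,\dots,r_{n-1}$.

Then $(\varphi_n)$ converges pointwise to a nondegenerate embedding $\varphi'$. The paths $\exp(-ish_n)$, $0\le s\le1$, show that $\varphi'$ is asymptotically unitarily equivalent to $\varphi$. In particular, the two maps are homotopic on every ideal, so $\varphi'$ satisfies the hypotheses of Theorem C.

Replace $\varphi$ by $\varphi'$. By (J1), we now have $A\subset N$.

### Step 2. There is a unitary $u\in A_\omega\cap B'$ with $uAu^*\subset B_\omega+J$.

Take $(D_n)$ satisfying (E1) and (E2). By Proposition 3.4 for $A$, choose finite-dimensional algebras $\tilde D_n$ with $D_n\subset\tilde D_n\subset A$ such that each $a\in A$ is congruent modulo $J$ to a bounded sequence $a_n\in\tilde D_n$.

Since $V(B)=V(A)$, the inclusion $D_n\to B$ extends to a homomorphism $\tilde D_n\to B$ inducing the same map on $V$ as $\tilde D_n\subset A$. So there is a unitary $u_n\in A\cap D_n'$ with $u_n\tilde D_nu_n^*\subset B$.

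The inclusion $B\cap D_n'\subset A\cap D_n'$ is a direct sum of inclusions of the form $fBf\subset fAf$. By hypothesis these induce isomorphisms on $K_1$. After multiplying $u_n$ on the left by a unitary of $B\cap D_n'$, we may thus assume $u_n\in U_0(A\cap D_n')$. By (F3), $(u_n)=\exp(ih)$, where $h=(h_n)$ is a bounded self-adjoint sequence with $h_n\in A\cap D_n'$.

By (J1) we have $h\in N$, and by (E2) we have $[h,B]\subset J$. By (J2), choose a positive contraction $k\in J\cap B'$ acting as a unit on $[h,B]$. Then $h'=(1-k)h(1-k)$ commutes with $B$, and $h'-h\in J$.

Put $u=\exp(ih')$. Then $uau^*$ is congruent modulo $J$ to $(u_na_nu_n^*)\in B_\omega$, as required.

Write $\rho=\operatorname{Ad}u|_A:A\to N$. This map is the identity on $B$. Also $\rho^{-1}(J)=0$, because every nonzero ideal of $A$ contains a nonzero projection $p\in B$, and $\|p\|_{(p)}=1$.

### Step 3. There is a homomorphism $\sigma:A\to B_\omega$ that is the identity on $B$ and agrees with $\rho$ modulo $J$.

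By Step 2, there is a separable C\*-algebra $S\subset B_\omega\cap(\rho(A)+J)$ that contains $B$ and maps onto $(\rho(A)+J)/J\cong A$. Take $K$ from Corollary 6.2 with $C=B$, and put $E=S+K$. We get an extension
$$0\to K\to E\to A\to0,$$
which is split over $B$ by the inclusion.

Apply Proposition 5.2 to its Busby map. The algebra $E$ is the pullback of $M(K)$ and $A$ over $Q(K)$. So we obtain a homomorphism $A\to E_\omega$ that is the identity on $B$ and lifts the constant embedding $A\to A_\omega$.

Its coordinates are maps $A\to E\subset B_\omega$. On any finite set, and to any accuracy, suitable coordinates are homomorphisms, fix $B$, and agree with $\rho$ modulo $J$. Reindexing gives $\sigma$.

### Step 4. Conclusion.

Apply Corollary 6.2 with $C=A$ and $S=C^*(\rho(A),\sigma(A))$. Then apply Proposition 5.3 to the induced maps $A\to M(K)$.

For a unitary $v\in1+K$, the element $v\rho(a)v^*-\sigma(a)$ lies in $K$. Its norms in $M(K)$ and in $A_\omega$ therefore agree. Hence $\rho$ and $\sigma$ are approximately unitarily equivalent in $A_\omega$.

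Taking coordinates of the unitaries $vu$, we find unitaries $z_n\in A$ with
$$\|[z_n,b]\|\to0\quad(b\in B),\qquad\operatorname{dist}(z_naz_n^*,B)\to0\quad(a\in A).$$
By Elliott's one-sided intertwining [Ro, Proposition 2.3.5], an inclusion of separable algebras with this property is approximately unitarily equivalent to an isomorphism. ∎

## 8. Proofs of Theorem A and the corollaries

It remains to map an A𝕋 model into $A$. The argument is a version of Elliott's [El2]; we include it because the target is not yet known to be A𝕋.

Let $\Lambda_n$ be the scalar diagonal matrix in which each $n$-th root of unity occurs $2n$ times.

**Lemma 8.1.** *Let $u,v$ be homotopic unitaries in a unital algebra of real rank zero. Then $u\oplus\Lambda_n$ is within $17/n$ of a unitary conjugate of $v\oplus\Lambda_n$.*

*Proof.* By [Li1] there are unitaries $u=w_0,w_1,\dots,w_n=v$ with $\|w_i-w_{i+1}\|\le4/n$. Put $Y=\bigoplus_{i<n}(w_i^*\oplus w_i)$. Then $u\oplus Y$ is within $4/n$ of $w_0\oplus\bigoplus_{i<n}(w_i^*\oplus w_{i+1})$, which is conjugate to $v\oplus Y$.

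The unitary $Y$ is homotopic to $1$. So it is within $2\pi/n$ of a unitary $y=\sum_{\zeta^n=1}\zeta p_\zeta$. The column $(p_\zeta)_\zeta$ is an isometry exhibiting $y$ as a direct summand of $\Lambda_n$. The total error is at most $(4+4\pi)/n<17/n$. ∎

**Proof of Theorem A.** Necessity is standard [El2, Ro]. For sufficiency, note that $A$ has an increasing approximate unit of projections and that the hypotheses pass to corners. An inductive limit of A𝕋 algebras is A𝕋. So we may assume that $A$ is unital, and then $A\in\mathcal R$.

We use two known results.

- For real rank zero and stable rank one, $K_*(A)$ has the Riesz decomposition property. If it is also unperforated, it is order isomorphic to $K_*$ of an A𝕋 algebra of real rank zero [El1, El2]. We may take this algebra unital, with the classes of the units matched.
- A unital inductive limit of algebras $\bigoplus_iM_{k_i}(C(\mathbb T))$ has real rank zero if and only if it has small eigenvalue variation [BBEK]. This means that, for each self-adjoint element, the oscillation of the ordered eigenvalues of its images tends to zero uniformly over the blocks.

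*The model.* Write the algebra from the first result as $\varinjlim B_m$. Each partial map between blocks has a $K_0$-multiplicity $r$ and a $K_1$-multiplicity $l$.

Given a stage and an integer $L$, every partial map to a sufficiently late stage has $r\ge L$ or $l=0$. This is the dichotomy of [GJLP2, Lemma 2.20], due to Pasnicu. To check it here, suppose $r<L$ and the eigenvalues of the image of $\operatorname{Re}z$ each vary by less than $2/L$. Then they do not cover $[-1,1]$. So the image of $z$ has a gap in its spectrum, and $l=0$.

Pass to a subsequence and replace the connecting maps by maps $\chi_m:B_m\to B_{m+1}$ with the same multiplicities, defined as follows.

- A partial map with $l=0$ becomes a sum of evaluations at $1$.
- A partial map with $l\neq0$ sends the generator $z$ to $z^l\oplus\Lambda_{n_m}\oplus1\oplus\dots\oplus1$.

The integer $n_m$ is chosen before the stage $B_{m+1}$, so it can be as large as we wish. The new limit $B$ has the same ordered K-theory. Let $\gamma:K_*(B)\to K_*(A)$ be the resulting unital order isomorphism.

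For any $\lambda\in\mathbb T$, the eigenvalues of $\lambda\oplus\Lambda_n$ can be matched with those of $1\oplus\Lambda_n$ within $2\pi/n$. So if $n_m$ grows fast enough, the new system has small eigenvalue variation. Then $B\in\mathcal R$.

*The map.* By cancellation and positivity of $\gamma$, there are unital homomorphisms $\psi_m:B_m\to A$ inducing the maps on $K_*$ prescribed by $\gamma$.

After a unitary conjugation, $\psi_{m+1}$ and $\psi_{m+2}\chi_{m+1}$ agree on matrix units. By (F3), their values on each circle generator are then homotopic in the corresponding corner of $A$.

Put $\theta_m=\psi_{m+1}\chi_m$, and apply Lemma 8.1 to each partial map of $\chi_m$ with $l\ne0$. After a further conjugation, $\theta_m$ and $\theta_{m+1}\chi_m$ agree on matrix units and differ by at most $17/n_m$ on the circle generators. If $n_m$ grows fast enough, suitable conjugates of the $\theta_m$ therefore converge on each stage. They define a unital homomorphism $\varphi:B\to A$ with $K_*(\varphi)=\gamma$.

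By cancellation, $V(\varphi)$ is an isomorphism. By (F3), for an ideal $I$ of either algebra, $K_0(I)$ is the corresponding order ideal and
$$K_1(I)=\{y:(x,y)\ge0\text{ for some }x\in K_0(I)\}.$$
So each map $\varphi^{-1}(I)\to I$ is an isomorphism on K-theory. Both ideals satisfy the UCT, so this map is a KK-equivalence. Theorem C gives $A\cong B$. ∎

**Proof of Corollary B.** AF algebras have all the listed properties. Conversely, Theorem A shows that an algebra with these properties is A𝕋. An A𝕋 algebra of real rank zero with $K_1=0$ is AF by Elliott's classification [El2]. ∎

**Proof of Corollary D.** (1) A homotopy equivalence of unital algebras is unital and induces an isomorphism on $V$. Ideals are generated by projections, and homotopic projections generate the same ideal. So the homotopies restrict to corresponding ideals, and Theorem C applies.

(2) The algebra $A\otimes\mathcal Q$ is nuclear, of real rank zero and stable rank one. Its ideals $I\otimes\mathcal Q$ satisfy the UCT. Its group $K_*$ is unperforated, because multiplication by each positive integer is an order automorphism. So it is A𝕋 by Theorem A, and A𝕋 algebras embed in AF algebras (see [Sc3]). ∎
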